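\documentclass[a4paper,12pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\perf}{perf}

\title[The Fukaya category of an ample divisor]
{On the Fukaya category of a smooth ample divisor
in a Calabi--Yau manifold}
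\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Fukaya category of a sufficiently ample smooth divisor
in a Calabi--Yau manifold of any dimension
is the quotient of the wrapped Fukaya category of its complement
by the proper objects,
and deduce a conjecture of Lekili and Ueda
for all polarized K3 surfaces
and for base loci of pencils of Calabi--Yau hypersurfaces in projective spaces.
\end{abstract}

\maketitle

Let $X$ be a smooth complex projective variety of dimension $n \ge 2$,
carrying a smooth ample divisor $D$ with $K_X \sim (\nu-1) D$
for a positive integer $\nu$.
The Calabi--Yau case is $\nu = 1$.
A section of $K_X$ with divisor $(\nu-1)D$
is a volume form $\eta$ on $U = X \setminus D$,
which we use to grade the wrapped Fukaya category $\cW(U)$.
The divisor $D$ is of general type,
and its Fukaya category $\cF(D)$ is $\bZ/2\nu\bZ$-graded.
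We regard it as a $2\nu$-periodic $\bZ$-graded category.
All Fukaya categories are linear over $\bC$.
They and their quotients are replaced by split-closed triangulated envelopes.

An object $P$ of $\cW(U)$ is \emph{proper}
if $\Hom^*(L,P)$ has finite total dimension for every object $L$.
Proper objects form a thick subcategory $\cP(U)$,
which contains the category $\cF(U)$
split-generated by closed exact Lagrangians.

\begin{conjecture}[{Lekili--Ueda \cite[Conjecture 1.5]{LU1}}] \label{cj:LU}
If $X$ is Calabi--Yau, then
\begin{align} \label{eq:LU}
  \cW(U)/\cF(U) \simeq \cF(D).
\end{align}
\end{conjecture}

The conjecture was made in order to derive mirror symmetry for $D$
from mirror symmetry for the affine variety $U$.
It is proved in \cite{LU2} for K3 surfaces of degree $2$,
by finding the mirror of $U$
and comparing it with Seidel's mirror of the genus two curve \cite{Se11}.
The mirror of $U$ is now known for every polarized K3 surface
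by Hacking and Keating \cite{HK},
and mirrors of curves of higher genus are given in \cite{Ef,PS1}.
A variant for surfaces,
with the Rabinowitz Fukaya category $\cR(U)$ of \cite{GGV}
in place of the quotient,
is proposed in \cite[Conjecture 6.14]{PS2}.
We know of no earlier case with $n \ge 3$.

We work without a mirror, under two assumptions:
\begin{enumerate}
  \item[(A1)] $D$ is a member of a Lefschetz pencil on $X$.
  A singular member may have several nodes.
  \item[(A2)] $\nu \, D \cdot A \ge n-1$
  for every $A \in \pi_2(X)$ with $D \cdot A > 0$.
\end{enumerate}
The first holds if $D$ is very ample.
The second is automatic for surfaces and for abelian varieties,
and holds whenever $D \in |kH|$ with $k \ge n-1$.
Thus both hold for all sufficiently high multiples of any polarization
on any Calabi--Yau manifold.
As in \cite{Se15},
we build $\cF(D)$ from Lagrangians
which are exact in the complement of an ample divisor,
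namely the base locus of the pencil.
The definition is recalled below.
For a curve in a Calabi--Yau surface
it gives the category of all balanced curves.

\begin{theorem} \label{th:main}
Assume \textup{(A1)} and \textup{(A2)}.
There is a functor $\Phi \colon \cW(U) \to \cF(D)$,
sending Lefschetz thimbles to their vanishing cycles,
which induces an equivalence
\begin{align} \label{eq:main}
  \cW(U)/\cP(U) \simeq \cF(D).
\end{align}
Moreover, one has
\begin{align} \label{eq:Rab}
  \cR(U) \simeq \cF(D).
\end{align}
\end{theorem}

For mirror symmetry,
\eqref{eq:main} serves the same purpose as \eqref{eq:LU};
see Corollary \ref{cr:mirror}.
The two coincide when $\cF(U) = \cP(U)$,
an equality anticipated in \cite{LU1} for Milnor fibers.

\begin{theorem} \label{th:literal}
One has $\cF(U) = \cP(U)$, and \eqref{eq:LU} holds,
in each of the following cases:
\begin{enumerate}
  \item $D$ is any smooth ample divisor in a K3 surface $X$.
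  \item \textup{(A1)} and \textup{(A2)} hold,
  and $D$ is the base locus of a Lefschetz pencil having $X$ as a member.
  For example, $X$ is a hypersurface of degree $n+2$ in $\bP^{n+1}$
  and $D$ is cut out by a general hypersurface of the same degree.
  \item $U$ is the Milnor fiber of a homogeneous polynomial
  in $n+1$ variables, of degree at least $2n$,
  with an isolated critical point,
  and $D$ is the hypersurface in $\bP^n$ defined by that polynomial.
\end{enumerate}
\end{theorem}

The functor $\Phi$ comes from the normal circle bundle of $D$,
viewed as a Lagrangian correspondence from $U$ to $D$.
We show that $\Phi$ is bijective on morphisms of large degree.
Since its target is periodic, this forces it to be a quotient functor.
The correspondence underlies Biran's circle bundle construction \cite{Bi},
and Kuwagaki, Petr, and Shende \cite{KPS} use it
to compute Floer cohomology over the Novikov ring
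from a filling of a prequantization bundle.
Symplectic cohomology of divisor complements
is expressed in terms of $D$ in \cite{DL}.
The result closest to \eqref{eq:Rab} is due to Bae, Kang, and Kim \cite{BKK},
who identify the Rabinowitz Floer homology ring of a Legendrian lift
with the quantum homology ring of a positively monotone Lagrangian.

\medskip

We first fix the geometry.
Put $m = n-1$, and let $\omega$ be a K\"ahler form Poincar\'e dual to $D$.
The complement of $D$ is the interior of a Liouville domain
whose boundary is the normal circle bundle $\pi \colon S \to D$ \cite{Gi}.
The Liouville form $\lambda$ restricts to a connection form $\alpha$ on $S$
with $d\alpha = \pi^*\omega$,
whose Reeb flow is the circle action of period $1$.
From now on $U$ denotes the completion.
It has an end $[1/2,\infty) \times S$ with radial coordinate $\rho$,
on which $\lambda = \rho\alpha$,
and we identify $S$ with $\{\rho = 1\}$.
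We write $\pi$ also for the projection of the end to $D$, and
\begin{align}
  c \colon U \to X
\end{align}
for the continuous map which is the inclusion inside $S$
and equals $\pi$ on $\{\rho \ge 1\}$.
Since $TU|_S \cong \bC \oplus \pi^* TD$,
the form $\eta$ trivializes $\pi^* K_D$.

Let $s_\infty$ and $s_0$ span the pencil, with $s_\infty$ defining $D$.
Let $B$ be the base locus and put $F = D \setminus B$.
The restriction of $s_0$ to $D$ gives a section $\sigma \colon F \to S$,
and $\sigma^*\alpha$ is a Liouville form on $F$.
Fix a large Liouville domain $F_0 \subset F$.
The function $f = s_0/s_\infty$ presents $U$, up to Liouville deformation,
as the total space of a Lefschetz fibration with Weinstein fiber $F_0$.
The pages of the open book on its boundary $S$
are the Reeb translates of $\sigma(F)$;
see \cite[Section 19]{Se08} and \cite{CDvK}.
Let $V_1, \ldots, V_r \subset F_0$ be a distinguished basis of vanishing cycles,
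and $L_1, \ldots, L_r \subset U$ the thimbles.
The thimbles generate $\cW(U)$
\cite[Corollary 1.17 and Theorem 1.20]{GPS2}.
The boundary of $L_i$ is a Legendrian lift of the copy of $V_i$ in a page.
After an isotopy we may therefore assume that $L_i$ is conical on the end,
and that $\pi$ maps $L_i \cap S$ diffeomorphically onto $V_i$.
Then $c(L_i)$ is a Lagrangian disc in $X$ with boundary $V_i$.

A \emph{brane} is a closed connected exact Lagrangian $V$
in the interior of $F_0$,
with a primitive of $\sigma^*\alpha|_V$, a grading, and a spin structure,
such that every disc in $D$ with boundary on $V$ and positive area
has Maslov index at most $1-m$.
The area of a disc is its intersection number with $B$,
and its Maslov index is $-2\nu$ times its area,
so the last condition is empty for $n \le 4$.
It always holds for $V_i$ by (A2),
because a disc on $V_i$ can be closed up inside $c(L_i)$
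to a sphere of the same area.
Rotating $\sigma(V)$ by minus the primitive
gives a Legendrian lift $\Lambda_V \subset S$.
We arrange that $\Lambda_{V_i} = L_i \cap S$.

The complex $CF^*(V,V')$ is generated by \emph{lifted chords},
i.e., Hamiltonian chords from $V$ to $V'$
with a homotopy class of lifts to paths from $\Lambda_V$ to $\Lambda_{V'}$.
A lifted chord $x$ has a degree $|x| \in \bZ$,
defined by the trivialization of $\pi^*K_D$,
and a length $\ell(x) = \int_x \alpha$.
Adding a Reeb orbit to the lift defines an invertible operator $\beta$,
and $K_D \sim \nu D|_D$ gives
\begin{align} \label{eq:beta}
  |\beta x| = |x| + 2\nu, \qquad \ell(\beta x) = \ell(x) + 1.
\end{align}
Given lifts of the inputs of a polygon,
there is a unique lift of the output for which the polygon lifts to $S$,
and the polygon contributes to that generator.
The generators then determine the index and the area.
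Equivalently, each chord has a preferred lift determined by $\sigma$,
and a polygon $v$ is counted with weight $\beta^{-v \cdot B}$.

We fix a countable set of branes containing the $V_i$.
For each member $V$ and each $i$,
we also fix a Hamiltonian isotopy from $V$ to a member transverse to $V_i$.
Let $J_D$ be generic among the compatible almost complex structures on $D$
which preserve $B$ and are of contact type near $\partial F_0$.
Simple spheres in $D$ or in $B$ have virtual dimension at most $-6$ by (A2),
and simple discs on a brane have virtual dimension at most $-2$.
If there is a non-constant disc, then there is a simple one \cite{La}.
Hence $J_D$ has no non-constant spheres,
and no non-constant discs on our branes or along our isotopies.
We keep $J_D$ fixed and achieve regularity
by Hamiltonian terms supported in the interior of $F_0$
(for strips, by the argument of \cite[Theorem 5.1(ii)]{FHS}).
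The construction of \cite{Se08} now defines $\cF(D)$.
The next lemma shows that the choice of the countable set does not matter.
Its proof is Seidel's twisting argument,
carried out over a polynomial ring.

\begin{lemma} \label{lm:generation}
For any brane structures on $V_1, \ldots, V_r$,
these objects split-generate $\cF(D)$.
\end{lemma}

\begin{proof}
Put $q = \beta^{-1}$, which has degree $-2\nu$.
By positivity of intersections with $B$,
the $\bC[q]$-spans of the preferred lifts form an $A_\infty$-category $\cF^+$,
and $\cF^+/q$ is a full subcategory of the exact Fukaya category of $F_0$.
Identify branes with their Yoneda modules over $\cF^+$.
For a module $N$, let $T_i N$ be the cone of the evaluation map
$N(V_i) \otimes_{\bC[q]} V_i \to N$,
and put $T = T_1 \cdots T_r$.
Since $q$ has negative degree,
a finite free complex over $\bC[q]$
is an iterated cone of shifts of $\bC[q]$.
Hence for any brane $V$,
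the cone of the natural morphism $\theta \colon V \to T^k V$
lies in the triangulated envelope of the $V_i$.
It suffices to show that $\theta = 0$ for some $k$,
since $V$ is then a summand of a shift of this cone.

Modulo $q$, the functor $T_i$ acts on closed exact Lagrangians
as the Dehn twist along $V_i$ \cite[Corollary 17.17]{Se08}.
The product of these Dehn twists acts as the shift $[2\nu+2]$
\cite[Section 19]{Se08}:
the monodromy around $f = \infty$ is trivial away from $B$,
and the relative volume form $\eta/df$
vanishes to order $\nu+1$ along that fiber.
Therefore the finite free complex $E = (T^kV)(V)$ satisfies
\begin{align} \label{eq:vanishing}
  H^d(E/q) = 0 \quad \text{for } d > m - k(2\nu+2).
\end{align}
As $E$ is bounded above, the exact sequences
\begin{align}
  H^{d+2\nu}(E) \xrightarrow{\ q\ } H^d(E) \to H^d(E/q)
\end{align}
show by descending induction that $H^d(E) = 0$ in the same range.
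Thus $\theta \in H^0(E)$ vanishes once $k(2\nu+2) > m$.

When $m = 1$, the cited description of $T_i$
assumes that $V_i$ has the bounding spin structure.
An exact circle is non-zero in $H_1(F_0;\bZ/2\bZ)$ by Stokes' theorem,
so the other spin structure is obtained from this one
by tensoring with a $\{\pm 1\}$-local system on $F_0$.
This conjugates $T_i$ by an autoequivalence
which changes only spin structures,
and \eqref{eq:vanishing} remains true.
\end{proof}

When $n = 2$ and $\nu = 1$,
the bundle $S$ is the unit tangent bundle of $D$,
and $\cF(D)$ is the category of balanced curves of \cite{Se11}.
Indeed, an essential simple closed curve can be pushed across points of $B$
until its rotation number in $F$ vanishes.
It is then non-zero in $H_1(F)$, hence isotopic in $F$ to an exact curve.
An exact curve with rotation number zero is balanced,
and isotopic balanced curves are Hamiltonian isotopic.

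\medskip

We now turn to the Lagrangian correspondence
\begin{align}
  C = \{ (s, \pi(s)) \mid s \in S \} \subset U^- \times D,
\end{align}
where $U^-$ carries the form $-d\lambda$.
It is compact of dimension $2m+1$.
It is also spin, since $TC \oplus \bR \cong TU|_S$,
and we fix a spin structure.
On $U^- \times D$ we use only compatible almost complex structures of the form
\begin{align} \label{eq:J}
  J(x,y) = (-J_U(x,y)) \oplus J_D(y),
\end{align}
where $J_U$ is of contact type and independent of $y$ outside a compact set.

\begin{lemma} \label{lm:nodisc}
No $J$ of the form \eqref{eq:J} has a non-constant sphere.
For generic $J_U$, and along generic paths of such,
$C$ bounds no non-constant $J$-holomorphic disc.
\end{lemma}

\begin{proof}
The projection to $D$ is holomorphic.
A sphere therefore lies in a copy of the exact manifold $U$,
and is constant.

Let $(u,v)$ be a non-constant disc on $C$.
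The maps $c \circ u$ and $v$ glue to a sphere $A$ in $X$,
and the area of the disc is $D \cdot A$.
The bundles $u^*TU$ and $v^*(\bC \oplus TD)$ glue
to the pull-back of the logarithmic tangent bundle of $(X,D)$,
whose first Chern class is $-\nu D$.
The Maslov index is thus $-2\nu\, D \cdot A \le -2m$,
and the virtual dimension is at most $(2m+1) - 3 - 2m = -2$.
By \cite{La}, it remains to show that simple discs
can be made regular by varying $J_U$.

The map $u$ is not constant,
since otherwise $v$ would be constant on the boundary, and hence constant.
So there is an open set of injective points of $(u,v)$ near the boundary
where $du \ne 0$.
Let $(\zeta_U, \zeta_D)$ annihilate the image of the universal linearized operator.
Varying $J_U$ shows that $\zeta_U$ vanishes on this open set.
The linearized operator is triangular,
so $\zeta_U$ satisfies a Cauchy--Riemann equation by itself,
and vanishes identically.
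Along the boundary $(\zeta_U,\zeta_D)$ annihilates $TC$,
and $TC \to TD$ is surjective.
Hence $\zeta_D$ vanishes on the boundary,
and then everywhere by unique continuation.
\end{proof}

We use the definition of $\cW(U)$ in \cite[Section 3]{GPS1}.
Choose cofinal sequences $L_i^{(w)}$, $w = 0, 1, \ldots$,
of positive wrappings of the thimbles,
in general position with respect to each other and to $S$.
Let $\cO$ be the directed $A_\infty$-category on these objects,
whose non-identity morphisms are the Floer complexes
from more wrapped to less wrapped objects.
Its localization at the continuation elements generates $\cW(U)$, and
\begin{align}
  HW^*(L_j,L_i) = \varinjlim_w HF^*(L_j^{(w)}, L_i).
\end{align}

The correspondence $C$ defines an $A_\infty$-bimodule $M(L,V)$,
contravariant in $L \in \cO$ and covariant in the brane $V$,
by counting quilted strips \cite{WW,Ma}.
A generator of $M(L,V)$ consists of a point $s \in L \cap S$,
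a Hamiltonian chord from $\pi(s)$ to $V$,
and a homotopy class of lifts of that chord to paths from $s$ to $\Lambda_V$.
The domain of a quilt is $\bR \times [-1,1]$
with punctures on both boundary components, up to translation.
The lower half is mapped to $U$ by $u$, with boundary on objects of $\cO$,
and the upper half is mapped to $D$ by $v$, with boundary on branes.
Along the \emph{seam} $\bR \times \{0\}$ we require $(u,v) \in C$.
Near the seam, the folded map $(u(a,-t), v(a,t))$
solves Floer's equation for domain-dependent structures of the form \eqref{eq:J},
which on the seam equal one fixed structure without discs.
For $|t| \ge 1/2$ the equations for $u$ and $v$ are decoupled.
We take the strip-like ends to be given by M\"obius transformations,
so that gluing preserves the seam,
and choose the perturbation data consistently with those of $\cO$ and $\cF(D)$.

If $v$ is lifted to $S$ so as to agree with $u$ along the seam,
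the two halves form a single polygon in $U$.
This determines the lift of the output from those of the inputs.
As before, the generators then determine the area by Stokes' theorem,
and the index by means of $\eta$.
Regularity follows from the argument in Lemma \ref{lm:nodisc},
by varying $J_U$ for strips without punctures
and compactly supported Hamiltonian terms for $u$ otherwise.
The maximum principle keeps $u$ in a compact set.
Sphere and disc bubbles are excluded by exactness,
by the choice of $J_D$, and by Lemma \ref{lm:nodisc}.
The ends of one-dimensional moduli spaces
therefore give the bimodule equations.
Signs come from the spin structures on $C$ and $L \times V$ \cite{WW2}.

The usual continuation arguments show that $H^*M(L,V)$
and the two actions on it are independent of the auxiliary data,
and invariant under compactly supported Hamiltonian isotopies of $L$.
To change the structure on the seam,
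one uses a generic path as in Lemma \ref{lm:nodisc}.
Moreover, a continuation element for a positive isotopy from $L$ to $L^+$
induces an isomorphism
\begin{align} \label{eq:local}
  H^*M(L,V) \xrightarrow{\sim} H^*M(L^+,V).
\end{align}
Indeed, by gluing, this map counts quilted strips
with a moving boundary condition (cf.~\cite[Section 3.3]{GPS1}).
Up to compactly supported isotopies,
we may assume that the motion takes place in $\{\rho > 2\}$.
The integrated maximum principle \cite[Lemma 7.2]{AS}
then confines $u$ to $\{\rho \le 2\}$,
where nothing moves, and the map is the identity.

\begin{proposition} \label{pr:compute}
For suitable gradings and spin structures on the $V_i$,
there are classes $e_i \in H^0M(L_i,V_i)$ with the following properties:
\begin{enumerate}
  \item The map $HF^*(V_i,V) \to H^*M(L_i,V)$, $x \mapsto x e_i$,
  is bijective for every brane $V$.
  \item The map $HW^d(L_j,L_i) \to H^dM(L_j,V_i)$, $x \mapsto e_i x$,
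  defined using \eqref{eq:local}, is bijective for $d \gg 0$.
\end{enumerate}
In addition, $HW^d(L_j,L_i)$ is finite-dimensional for all $d$,
and vanishes for $d \ll 0$.
\end{proposition}

\begin{proof}
The Lagrangians $C$ and $L_i \times V_i$ intersect cleanly
along the sphere $\Lambda_{V_i}$.
We call a quilted end labeled by $(L_i,V_i)$ \emph{free}
if it has no Hamiltonian term
and the quilt may converge there to any point of this sphere,
with the constant lift.
We use the Fredholm theory and compactness for such ends from \cite{Po}.
A non-constant strip with both ends on $\Lambda_{V_i}$
gives a disc $(c \circ u) \cup v$ in $X$ with boundary on $c(L_i)$.
Its area is thus $D \cdot A > 0$ for some $A \in \pi_2(X)$,
and the virtual dimension of such strips is
\begin{align}
  m - 2\nu\, D \cdot A - 1 \le -m-1.
\end{align}
They do not exist for generic $J_U$ or along generic paths,
so no breaking occurs at a free end.
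The orientation lines at a free end
form a $\{\pm 1\}$-local system on $\Lambda_{V_i}$.
It is trivial if $m \ge 2$,
and for $m = 1$ we choose the spin structure of $V_i$ which makes it trivial.

The count of rigid quilted strips whose incoming end is free
is therefore a cocycle.
Its class $e_i$ is compatible with changes of data,
and has degree zero for a suitable grading of $V_i$.
By gluing, the products with $e_i$ are induced by the chain maps
which count quilts with a free incoming end and one boundary puncture.
The puncture is on the upper boundary in case (1)
and on the lower boundary in case (2).
We show that these chain maps are triangular for convenient data.

In case (1) we may assume that $V$ is transverse to $V_i$.
Both complexes then have the lifted points of $V_i \cap V$ as a basis.

In case (2), let $L'$ be a small perturbation of $L_j$,
conical on the end and transverse to $L_i$,
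such that $V' = \pi(L' \cap S)$ is transverse to $V_i$.
Let $h_w(\rho)$ vanish for $\rho \le 2$,
be strictly convex on $(2,3)$,
and have generic slope $w$ for $\rho \ge 3$.
The images $L'_w$ of $L'$ under the time-one flows of the $h_w$ are cofinal.
The complex $M(L'_w,V_i)$ has the lifted points of $V' \cap V_i$ as a basis.
The set $L'_w \cap L_i$ consists of a finite set independent of $w$,
together with one point for each lifted point $x$ with $0 < \ell(x) < w$,
lying on the level $h_w'(\rho) = \ell(x)$.
We denote this intersection point also by $x$.

Let $J^0$ be a compatible almost complex structure on $U$ which, on the end,
sends $\rho\partial_\rho$ to the Reeb vector field
and is the lift of $J_D$ on $\ker\alpha \cap \ker d\rho$.
Then $\pi$ is holomorphic.
Call $(J^0,J_D)$, with no Hamiltonian terms, the \emph{split data}.
They need not be regular, and $C$ may bound discs for them.
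For any quilt, let $E$ be the $\omega$-area of $(c \circ u) \cup v$ in $X$, so that
\begin{align}
  E = \int_{u^{-1}(U \setminus \{\rho \ge 1\})} u^* d\lambda
    + \int_{u^{-1}(\{\rho \ge 1\})} u^*\pi^*\omega
    + \int v^*\omega.
\end{align}
Apply Stokes' theorem to the form which equals $\lambda$ inside $S$
and $\alpha$ outside.
It vanishes on the ends of $L_i$ and of $L'$,
and restricts to $d(h_w'(\rho))$ on the end of $L'_w$.
Hence, in both cases,
a quilt whose input and output are lifted points $x$ and $y$ satisfies
\begin{align} \label{eq:E}
  E = \ell(x) - \ell(y).
\end{align}

For the split data, all three integrands are non-negative.
If a non-constant solution has $E = 0$,
then $v$ is constant with some value $p$,
and $u$ lies in the half-cylinder $\pi^{-1}(p) \cap \{\rho \ge 1\}$.
The same holds for strips and discs which may break off.
Use coordinates $(\rho,\vartheta)$ on the universal cover of the cylinder,
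with $\vartheta$ the Reeb time.
There the seam is mapped to $\{\rho = 1\}$,
the lifts of $L_i$ are lines on which $\vartheta$ is constant,
and the lifts of $L'_w$ are translates of $\{\vartheta = h_w'(\rho)\}$.
Two such curves meet at most once,
so there are no non-constant strips or discs with $E = 0$.
For each lifted point $x$ which is an input,
there is exactly one quilt with $E = 0$, and its output is $x$.
We call it the \emph{model quilt}.
It is constant in case (1).
In case (2), $u$ is the Riemann map onto the triangle
\begin{align}
  \{ (\rho,\vartheta) \mid \rho \ge 1, \ h_w'(\rho) \le \vartheta \le \ell(x) \},
\end{align}
whose sides lie on $L'_w$, $L_i$, and $S$ in counterclockwise order.

The linearized operator at a model quilt is invertible.
To see this, note that it preserves the vectors tangent to the cylinder.
On these it is the operator of a constant strip
with boundary conditions $\bR$ and $\sqrt{-1}\,\bR$ in case (1),
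and of an embedded triangle with convex corners in case (2).
Both are invertible.
On the quotient, the variations of $\pi \circ u$ and $v$ match along the seam,
and the free end becomes a removable boundary puncture.
What remains is the operator of a constant strip in $T_pD$
with transverse Lagrangian boundary conditions, which is also invertible.
In particular, $x$ has the same degree in the source and in the target.

Fix an input $x$ and an output $y$ of the same degree with $\ell(y) \ge \ell(x)$.
Take a sequence of regular data without discs
which converges to the split data and has the same generators.
Quilts from $x$ to $y$ for these data have fixed area,
so a subsequence of any sequence of them
converges to a broken quilt, possibly with bubbles.
Every component of the limit has $E \ge 0$,
while the total is at most zero by \eqref{eq:E}.
Hence the limit is the model quilt, and $y = x$.
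Conversely, by the implicit function theorem,
the model quilt has a unique nearby solution for nearby data.
Since each degree contains finitely many generators,
we conclude that in any fixed finite range of degrees,
and for regular data close enough to the split data,
the chain map has the form
\begin{align} \label{eq:triangular}
  x \mapsto \pm x + \sum_{\ell(y) < \ell(x)} n_{x,y}\, y
\end{align}
on lifted points.
This proves (1).

By \eqref{eq:beta}, the quantity $|x| - 2\nu\,\ell(x)$ is bounded
on the lifted points of $V' \cap V_i$.
It follows that the dimension of $CF^d(L'_w,L_i)$ is bounded independently of $w$,
and is zero for all $w$ if $d \ll 0$.
This gives the last assertion.
It also follows that there is $d_0$ with the following property:
if $d \ge d_0$ and $w$ is large compared with $d$,
then the generators of $CF^d(L'_w,L_i)$
are precisely all the lifted points of degree $d$.
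For $d > d_0$ and large $w$,
the map \eqref{eq:triangular} is then bijective in degrees $d-1$, $d$, and $d+1$,
and hence on $H^d$.
Taking the limit over $w$ proves (2).
\end{proof}

The remaining step is algebraic.
It is modeled on Serre's description of coherent sheaves on a projective scheme
as graded modules modulo finite-dimensional ones.

\begin{lemma} \label{lm:algebra}
Let $\cW$ be a triangulated category over $\bC$
split-generated by an object $G$,
such that $\Hom^d(G,G)$ is finite-dimensional for all $d$ and zero for $d \ll 0$.
Let $\cP$ be the subcategory of proper objects.
Let $\Psi \colon \cW \to \cC$ be an exact functor
which is bijective on $\Hom^d(G,G)$ for $d \gg 0$,
and suppose that $\Psi G \cong \Psi G[N_0]$ for some $N_0 > 0$.
Then the following hold:
\begin{enumerate}
  \item The kernel of $\Psi$ is $\cP$,
  and there is a morphism $G \to G[N]$ with $N > 0$ whose cone is proper.
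  \item The induced functor $\cW/\cP \to \cC$ is fully faithful.
  \item If a morphism $G \to G[N]$ with $N \ne 0$ has a proper cone,
  then this cone split-generates $\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
The hypotheses on $\Hom^d(G,G)$ pass to cones and summands.
Thus for every $L$,
the space $\Hom^d(G,L)$ is finite-dimensional, vanishes for $d \ll 0$,
and maps bijectively to $\Hom^d(\Psi G,\Psi L)$ for $d \gg 0$.
The latter is periodic in $d$.
So $L$ is proper if and only if $\Hom^*(\Psi G,\Psi L) = 0$.
This means $\Psi L = 0$, as $\Psi L$ is split-generated by $\Psi G$.
A high power of the periodicity isomorphism lifts to a morphism
$s \colon G \to G[N]$, whose cone is killed by $\Psi$.
This proves (1).

It suffices to check (2) on morphisms from $G$ to its shifts.
We omit the shifts from the notation.
If $g \in \Hom^*(\Psi G,\Psi G)$,
then $g \circ \Psi(s^k)$ lifts to $\cW$ for large $k$.
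Since $s$ is invertible in $\cW/\cP$, the functor is full.
A morphism in $\cW/\cP$ has the form $t^{-1} g$,
where $g, t \colon G \to L$ and $t$ has a proper cone.
If its image vanishes, then $\Psi(g s^k) = 0$ for all $k$,
so that $g s^k = 0$ for large $k$.
Hence $g$ vanishes in $\cW/\cP$, and the functor is faithful.

For (3), let $s'$ be the given morphism,
$\cK \subset \cP$ the thick envelope of its cone,
and $P$ a proper object.
A morphism from $G$ to $P$ in $\cW/\cK$ has the form $t^{-1} g$,
where $t \colon P \to P'$ has its cone in $\cK$
and $g \in \Hom^*(G,P')$.
Since $P'$ is proper, $g (s')^k = 0$ for large $k$ by degree,
so $g$ vanishes in $\cW/\cK$.
As $G$ split-generates, $P$ is zero in $\cW/\cK$, i.e., $P \in \cK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Proposition \ref{pr:compute}(1) and the Yoneda lemma,
the module $M(L_i,-)$ is represented by $V_i$.
By \eqref{eq:local}, the same is true of $M(L_i^{(w)},-)$.
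The bimodule therefore defines an $A_\infty$-functor $\cO \to \cF(D)$.
It inverts the continuation elements by \eqref{eq:local},
and hence induces a functor
\begin{align}
  \Phi \colon \cW(U) \to \cF(D), \qquad \Phi(L_i) \cong V_i.
\end{align}
Under the isomorphism $HF^*(V_j,V_i) \cong H^*M(L_j,V_i)$ given by $e_j$,
the action of $\Phi$ on $HW^*(L_j,L_i)$ is $x \mapsto e_i x$.
Put $G = \bigoplus_i L_i$.
Proposition \ref{pr:compute}
and the isomorphism $\beta \colon \Phi G \to \Phi G[2\nu]$
verify the hypotheses of Lemma \ref{lm:algebra}.
So $\cW(U)/\cP(U) \to \cF(D)$ is fully faithful,
and it is an equivalence by Lemma \ref{lm:generation}.

The category $\cR(U)$ of \cite{GGV} has the same Lagrangians as objects as $\cW(U)$,
and there is a functor $\Psi \colon \cW(U) \to \cR(U)$
which fits into long exact sequences
\begin{align}
  \cdots \to HW^{n-d}(L_i,L_j)^\vee \to HW^d(L_j,L_i)
  \xrightarrow{\ \Psi\ } \Hom^d_{\cR(U)}(L_j,L_i) \to \cdots.
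\end{align}
Since $HW^*$ is bounded below,
$\Psi$ is bijective on $\Hom^d(G,G)$ for $d \gg 0$.
As $U$ is Weinstein, \cite[Theorem 1.1]{GGV} identifies $\cR(U)$
with the image of the Yoneda functor of $\cW(U)$
in modules valued in complexes modulo perfect complexes.
In particular $\Psi$ kills $\cP(U)$.
Lemma \ref{lm:algebra}(1), applied to $\Phi$,
now gives $\Psi G \cong \Psi G[N]$ with $N > 0$.
Lemma \ref{lm:algebra}(2), applied to $\Psi$,
gives $\cW(U)/\cP(U) \simeq \cR(U)$,
and \eqref{eq:Rab} follows.
\end{proof}

If $Y$ is a proper Gorenstein scheme over $\bC$,
then the proper objects of its bounded derived category $\coh Y$
are the perfect complexes.
Indeed, testing against skyscraper sheaves shows that
a proper object has finite injective dimension at each point,
and over a Gorenstein local ring this is equivalent to being perfect.
The converse follows from the same equivalence and the properness of $Y$.

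\begin{proof}[Proof of Theorem \ref{th:literal}]
In case (1), the symplectic type of $(X,D)$
depends only on the degree and the divisibility of $D$ (see \cite{LU2}).
We may thus assume that the Picard group is $\bZ H$
and that $D$ is general in $|kH|$.
By \cite{SD}, $D$ is very ample unless $H^2 = 2$ and $k \le 2$.
In these two cases $X$ is a double plane,
and a general pencil of lines or conics pulls back to a Lefschetz pencil.
So Theorem \ref{th:main} applies.
Hacking and Keating \cite{HK} prove that $\cW(U) \simeq \coh Y$
for a projective Type III K3 surface $Y$,
and that this equivalence restricts to $\cF(U) \simeq \perf Y$.
Hence $\cF(U) = \cP(U)$.

In case (3), let $\delta$ be the degree.
The closure $X$ of $U$ in $\bP^{n+1}$ is smooth,
$D$ is a hyperplane section,
and $\nu = \delta - n - 1 \ge n-1$.
So (A1) and (A2) hold here as well as in case (2).
Let $\tau$ be the boundary twist of $U$,
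which rotates the levels of $\rho$ in a shell by the Reeb flow,
through an angle varying from zero to a full turn.
In both cases $\tau$ is isotopic,
through compactly supported symplectomorphisms,
to a product of Dehn twists along Lagrangian spheres in $U$.
This is the monodromy relation of the pencil in case (2)
\cite[Section 19]{Se08},
and is proved in \cite{AA} in case (3).
Grade all these maps trivially at infinity.
By \eqref{eq:beta}, $\tau$ is then a shift by $N = \pm 2\nu$ inside the shell.
Undoing the rotation by an isotopy of the end
gives $\tau(L_i) \cong L_i[N]$ in $\cW(U)$.

For a Lagrangian sphere $Q \subset U$
and a Lagrangian disc $L$ which is conical at infinity,
there is a morphism $L \to \tau_Q(L)$ in $\cW(U)$ whose cone lies in $\cF(U)$.
To see this, attach a Weinstein handle along $\partial L$,
so that $L$ closes up to a graded exact sphere $\widehat{L}$.
By \cite[Corollary 17.17]{Se08} there is an exact triangle
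\begin{align}
  HF^*(Q,\widehat{L}) \otimes Q \to \widehat{L} \to \tau_Q(\widehat{L}),
\end{align}
and the restriction functor of \cite{AS} carries it
to the required triangle in $\cW(U)$.
Composing these morphisms gives $G \to \tau(G) \cong G[N]$
with cone in $\cF(U)$.
Lemma \ref{lm:algebra}(3) now shows that $\cF(U) = \cP(U)$.
\end{proof}

Theorem \ref{th:main} gives the reduction of mirror symmetry
for which Conjecture \ref{cj:LU} was intended,
whether or not $\cF(U)$ equals $\cP(U)$.

\begin{corollary} \label{cr:mirror}
Assume \textup{(A1)} and \textup{(A2)}.
Any equivalence $\cW(U) \simeq \coh Y$ with a proper Gorenstein scheme $Y$
induces an equivalence
\begin{align}
  \cF(D) \simeq \coh Y / \perf Y.
\end{align}
\end{corollary}

\begin{proof}
Properness of an object is invariant under equivalences,
so $\cP(U)$ corresponds to $\perf Y$,
and \eqref{eq:main} applies.
\end{proof}

\begin{remark}
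Three points remain open for $n \ge 3$.
We have not shown that $\cF(U) = \cP(U)$ beyond Theorem \ref{th:literal},
nor that Lagrangians in $D$ which are not exact in $F$
add nothing to $\cF(D)$.
We also have not treated divisors violating (A1) or (A2),
such as a hyperplane section of the quintic threefold.
In that example the lines on the quintic
give discs on $C$ of virtual dimension zero,
so the count in Lemma \ref{lm:nodisc} fails.
We expect that such discs in general
replace $\cF(D)$ in \eqref{eq:main} by a bulk deformation.
\end{remark}

\end{document}
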